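\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\par\medskip}
\newenvironment{remark}{\par\medskip\noindent{\bf Remark:}}{\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{Profinitely dense surface groups and the Prasad--Tits problem for $\SL_3(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\geq 3$. We show that $\SL_n(\Z)$ contains a closed surface group which maps onto every finite quotient of $\SL_n(\Z)$. The group is obtained by cutting and regluing finite covers of a surface, with rational gluing matrices that are close to the identity over the reals and far from it at finitely many primes. As a consequence $\SL_3(\Z)$, and each of its subgroups of finite index, has a maximal subgroup of infinite index that is not virtually free. This answers a question of Prasad and Tits in the case $n=3$, which is not covered by the counterexamples of Margulis and Soifer.
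\end{abstract}

\section{Introduction}

This paper is about maximal subgroups of $\SL_n(\Z)$, $n\geq 3$, which we study by means of flat bundles over closed surfaces.

A subgroup is called profinitely dense if it lies in no proper subgroup of finite index. In a finitely generated group every proper subgroup lies in a maximal one, and if the former is profinitely dense then the latter has infinite index. This is how Margulis and Soifer \cite{MS} answered Platonov's question on the existence of maximal subgroups of infinite index in $\SL_n(\Z)$. Their profinitely dense subgroups are free groups built by ping-pong. The construction was refined in \cite{SV}, \cite{AGS} and \cite{GM}.

Prasad and Tits asked whether every maximal subgroup of infinite index of $\SL_n(\Z)$, $n\geq 3$, is virtually free (see the survey \cite{GGS}). For $n\geq 4$ Margulis and Soifer gave a negative answer, with a maximal subgroup that contains $\Z^2$. As far as we know the case $n=3$ has remained open.

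The difficulty is that in dimension three the natural candidates leave no room for ping-pong. A Zariski dense subgroup of $\SL_3(\Z)$ containing $\Z^2$ acts minimally on the flag manifold, by Dey--Hurtado \cite{DH}, and it is not known whether $\Z^2*\Z$ embeds in $\SL_3(\Z)$. The surface subgroups of Kac--Vinberg \cite{KV} and Long--Reid--Thistlethwaite \cite{LRT} preserve a closed convex curve in the projective plane. If a line misses this curve then each of its points lies on a tangent line. So no flag is in general position with the limit set, and the usual way of adding free generators is not available.

We therefore make the surface group itself profinitely dense. Our main result (Theorem \ref{main} below) is that this can be done in $\SL_n(\Z)$ for every $n\geq 3$. The proof rests on an operation that we call splicing. It glues pieces of finite covers of a surface along a simple curve, after conjugating the representation on each piece by a rational matrix $u$ that commutes with the holonomy of the curve. There are three points: i) the covers can be chosen to absorb the denominators of $u$; ii) the new representation is faithful when $u$ is close to $1$ over $\R$, with a bound that does not depend on the covers; and iii) a suitable $p$-adic size of $u$ turns a deep congruence subgroup into one containing whole root subgroups of $\SL_n(\Z_p)$. Weak approximation lets us have ii) and iii) together. The negative answer to the question of Prasad and Tits is deduced in Theorem \ref{maximal}.

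Zariski dense surface subgroups of $\SL_n(\Z)$ were known before: see \cite{KV} and \cite{LRT} for $n=3$, Long--Thistlethwaite \cite{LT} for odd $n$, and Audibert--Douba--Lee--Marquis \cite{ADLM} for all $n\geq3$. Zariski density gives a closure of finite index in $\SL_n(\Zh)$, and what is new here is that the index can be made equal to one. Splicing is a form of bending \cite{JM}. Bending by integral elements of a centralizer was used to construct thin groups by Ballas--Long \cite{BL} and in \cite{LT}. The gluing of pieces taken from different arithmetic manifolds goes back to Gromov--Piatetski-Shapiro \cite{GPS}, and for commensurable ones to Agol \cite{Ag}.

We do not bound the genus of our surfaces, and we do not decide whether the maximal subgroups obtained are finitely generated.

\section{Surface groups and flat bundles}

An integer $n\geq 3$ is fixed throughout. Our conventions are these.

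\begin{itemize}
\item $E_{ij}$ are the matrix units. For $\gamma\in\SL_n(\Z)$, $Z(\gamma)$ is the centralizer of $\gamma$ in $\GL_n(\Q)$.

\item $\mathbb{A}_f$ is the ring of finite ad\`eles of $\Q$. The group $\SL_n(\Zh)=\prod_p\SL_n(\Z_p)$ is compact and open in $\SL_n(\mathbb{A}_f)$, and meets $\SL_n(\Q)$ in $\SL_n(\Z)$. The closure in $\SL_n(\mathbb{A}_f)$ of a subgroup $\Delta\subset\SL_n(\Q)$ is written $\overline{\Delta}$.

\item $K_p(k)$ is the kernel of $\SL_n(\Z_p)\to\SL_n(\Z/p^k\Z)$. It is normalized by $\GL_n(\Z_p)$.

\item $S$ is a closed connected oriented hyperbolic surface with base point $x$, and $\pi=\pi_1(S,x)$. A \emph{surface group} is a group isomorphic to such a $\pi$. Paths are composed from left to right. The geodesic flow on $T^1S$ is $\phi_t$, and $b(v)$ is the foot point of $v\in T^1S$.

\item A representation $\rho:\pi\to\SL_n(\R)$ has the flat bundle $E=\pi\backslash(\mathbb{H}^2\times\R^n)$, on which we fix a continuous norm. The fiber $E_x$ is $\R^n$, and $\rho(g)$ is the parallel transport along $g^{-1}$. Parallel transport along geodesics is denoted by $P^t_v:E_{b(v)}\to E_{b(\phi_tv)}$.

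\item The \emph{holonomy group} of a connected open set $Y\subset S$ is the image of $\pi_1(Y)$ under $\rho$. It is defined up to conjugation in $\rho(\pi)$.

\item A \emph{cut} is an oriented nonseparating simple closed curve $c$ through $x$. Cutting $S$ along $c$ gives a compact connected surface $X$ with two boundary circles $c^-$ and $c^+$, coming from the left and the right side of $c$. They contain copies $x^-$ and $x^+$ of $x$. We write $A(c)$ for the image of $\pi_1(X,x^-)$ in $\pi$.

\item A \emph{crossing arc} is a properly embedded arc $\tau$ in $X$ from $x^-$ to $x^+$. In $S$ it becomes a simple closed curve that crosses $c$ once. The letters $c$ and $\tau$ also stand for the corresponding elements of $\pi$.
\end{itemize}

Two facts about $\SL_n(\Z)$ will be needed. The first one is the congruence subgroup property and the second one is strong approximation.

\begin{theorem}\label{csp}
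(See \cite{BLS}, \cite{Me}.) Every subgroup of finite index of $\SL_n(\Z)$ contains a principal congruence subgroup. Hence a subgroup $\Delta$ is profinitely dense if and only if $\overline{\Delta}=\SL_n(\Zh)$.
\end{theorem}

\begin{theorem}\label{sa}
(See \cite{MVW}, \cite{We}.) If $\Delta\subset\SL_n(\Z)$ is finitely generated and Zariski dense in $\SL_n$, then $\overline{\Delta}$ is open in $\SL_n(\Zh)$.
\end{theorem}

To recognize faithful representations we use the semigroup of matrices with positive entries. We say that $\rho$ is \textbf{expanding} if there are $T>0$, $\eta>1$ and linear isomorphisms $f_v:\R^n\to E_{b(v)}$, $v\in T^1S$, with $\sup_v\|f_v^{\pm1}\|<\infty$, such that all entries of all the matrices
\[
M_v=f_{\phi_Tv}^{-1}\,P^T_v\,f_v
\]
are at least $\eta$. No continuity in $v$ is required. The property does not depend on the norm, and it passes to finite covers of $S$.

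\begin{lemma}\label{faithful}
An expanding representation is injective.
\end{lemma}

\begin{proof}
A product of $m\geq1$ of the matrices $M_v$ has entries at least $\eta^m$. The maps $f_v^{\pm1}$ and $(P_v^t)^{\pm1}$, $0\leq t\leq T$, are uniformly bounded. So there is $C>0$ with $\|P^t_v\|\geq C^{-1}\eta^{t/T}$ for all $v$ and all $t\geq0$. Therefore the geodesic loops at $x$ that represent elements of $\ker\rho$ have bounded length. It follows that $\ker\rho$ is finite, hence trivial, since $\pi$ has no torsion.
\end{proof}

Our first example is Fuchsian. The form $Q=x_1^2+x_2^2-3x_3^2$ has no nontrivial rational zero, so $\mathrm{SO}(Q,\Z)$ is a cocompact lattice in $\mathrm{SO}(Q,\R)$ (see \cite{BH}). We embed $L=\mathrm{SO}(Q)$ in $\SL_n$ as the upper left block. Let $\Gamma_0$ be a torsion free subgroup of finite index of $\mathrm{SO}(Q,\Z)$ contained in the identity component $L(\R)^{\circ}$. Then $\Gamma_0$ is the fundamental group of $S_0=\Gamma_0\backslash\mathbb{H}^2$.

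\begin{lemma}\label{fuchsian}
The inclusion $\Gamma_0\subset\SL_n(\Z)$ is expanding.
\end{lemma}

\begin{proof}
We have $T^1S_0=\Gamma_0\backslash L(\R)^{\circ}$. The foot point of $\Gamma_0g$ is the image of $go$, for a fixed $o\in\mathbb{H}^2$. The geodesic flow is right multiplication by a diagonalizable one-parameter group $a_t$ with eigenvalues $e^t,1,\ldots,1,e^{-t}$.

As $t\to+\infty$ the matrix $e^{-t}a_{-t}$ tends to a projection of rank one. All such projections are conjugate, so there is $h\in\GL_n(\R)$ for which every entry of $e^{-t}h^{-1}a_{-t}h$ tends to $1/n$. For $v=\Gamma_0g$ put $f_v(w)=[go,ghw]$. This is well defined and continuous in $v$, and $M_v=h^{-1}a_{-T}h$. For large $T$ all its entries are at least $2$.
\end{proof}

We now describe splicing. Let $\rho:\pi\to\SL_n(\Z)$ be a representation, $c$ a cut, and $\gamma=\rho(c)$. We may assume that $c$ is a geodesic. Indeed, this is achieved by pulling the metric back by a diffeomorphism isotopic to the identity, which does not affect the expanding property.

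For $u\in Z(\gamma)$ set
\[
\pi_u=\{g\in\pi:\ u\rho(g)u^{-1}\in\SL_n(\Z)\},\qquad
\rho_u(g)=u\rho(g)u^{-1}\quad(g\in\pi_u).
\]
If $mu$ and $mu^{-1}$ are integral then $\pi_u$ contains every $g$ with $\rho(g)\equiv1 \pmod{m^2}$. So $\pi_u$ has finite index and defines a finite cover $(S_u,x_u)$ of $(S,x)$. Since $c\in\pi_u$, the curve $c$ lifts with degree one to a simple closed curve $c_u$ through $x_u$. This curve is a cut, because its homology class projects to $[c]\neq0$. Let $X_u$ be the result of cutting $S_u$ along $c_u$.

A loop in $X$ based at $x^-$ whose class lies in $\pi_u$ lifts to a loop in $X_u$ based at $x_u^-$. That is, $A(c)\cap\pi_u\subset A(c_u)$, and so
\begin{equation}\label{piece}
\rho_u\bigl(A(c_u)\bigr)\ \supset\ u\,\rho\bigl(A(c)\bigr)\,u^{-1}\cap\SL_n(\Z).
\end{equation}

Take a sequence $u_0,\ldots,u_r$ in $Z(\gamma)$, with repetitions allowed and indices read modulo $r+1$. In the disjoint union of the $X_{u_i}$ glue $c_{u_i}^+$ to $c_{u_{i+1}}^-$, using the identification of both with $c$. We get a closed connected surface $S'$, and we call the $r+1$ glued circles its \emph{seams}. The maps $X_{u_i}\to S$ fit together into a finite covering $q:S'\to S$, and $S'$ is given the pulled back metric. Its base point is the point $x_{u_0}^-$ of the piece of index $0$.

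The piece $X_{u_i}$ carries the flat bundle of $\rho_{u_i}$. The fibers at $x_{u_i}^{\pm}$ are both $\R^n$, and along both boundary circles the holonomy is $u_i\gamma u_i^{-1}=\gamma$. Hence the identity of $\R^n$ glues these bundles into a flat bundle $E'$ over $S'$. Its representation $\rho'$ is the \textbf{splice} of $\rho$ along $c$ by $(u_0,\ldots,u_r)$.

Every loop in $S'$ is homotopic to a product of paths, each lying in one piece and having its ends among the points $x_{u_i}^{\pm}$. So $\rho'$ of the loop is a product of values of the $\rho_{u_i}$, which shows that
\[
\rho'\bigl(\pi_1(S')\bigr)\subset\SL_n(\Z).
\]
Choose a crossing arc $\tau_i$ in the piece of index $i$, and put
\[
h_0=1,\qquad h_{i+1}=h_i\,\rho_{u_i}(\tau_i).
\]
Reaching that piece along $\tau_0\cdots\tau_{i-1}$ we find
\begin{equation}\label{contains}
\rho'\bigl(\pi_1(S')\bigr)\ \supset\ h_i\,\rho_{u_i}\bigl(A(c_{u_i})\bigr)\,h_i^{-1},\qquad i=0,\ldots,r.
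\end{equation}

The degree of $S'$ over $S$ depends on the denominators of the $u_i$. It is essential that the neighborhood in the next statement does not.

\begin{proposition}\label{stable}
Suppose that $\rho$ is expanding. There is an open neighborhood $U$ of $1$ in $\GL_n(\R)$, depending only on $S$, $c$ and $\rho$, such that every splice of $\rho$ along $c$ by elements of $U\cap Z(\gamma)$ is expanding.
\end{proposition}

\begin{proof}
Let $T$, $\eta$ and $f_v$ be as in the definition. The matrix $u_i^{-1}$ intertwines $\rho_{u_i}$ with the restriction of $\rho$. So it extends to an isomorphism $\iota_i$ of flat bundles from $E'$ to $q^*E$ over the piece of index $i$. On the seam between the pieces $i$ and $i+1$, the map $\iota_{i+1}\iota_i^{-1}$ is the parallel automorphism of $E|_c$ whose value at $x$ is $u_{i+1}^{-1}u_i$. Call these automorphisms and their inverses the \emph{jumps}.

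The value of a jump at a point of $c$ is the conjugate of its value at $x$ by the transport along a subarc of $c$, and these transports and their inverses are bounded. Thus, given $\varepsilon>0$, there is $U$, depending only on $S$, $c$, $\rho$ and $\varepsilon$, such that all jumps are everywhere within $\varepsilon$ of the identity when all $u_i$ lie in $U$.

Choosing one of the two sides on each seam we obtain isomorphisms $\iota_y:E'_y\to E_{q(y)}$ for all $y\in S'$. They and their inverses are bounded, because there are finitely many pieces and each is compact. For $w\in T^1S'$ with image $v\in T^1S$ let $f'_w=\iota_{b(w)}^{-1}f_v$. Then $\sup_w\|(f'_w)^{\pm1}\|<\infty$. The matrix attached to these frames is
\[
M'_w=f_{\phi_Tv}^{-1}\,R_w\,f_v ,
\]
where $R_w$ is the transport $P_v^T$ with jumps inserted at some of the times $t\in[0,T]$ for which $b(\phi_tv)\in c$, at most one at each time. If the geodesic of $v$ runs inside $c$ then no jump is inserted, since the geodesic of $w$ either stays in a seam or misses all seams.

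The lifts of $c$ to $\mathbb{H}^2$ form a locally finite family of geodesics, and $S$ is compact. So there is $N$, depending only on $S$, $c$ and $T$, such that a geodesic segment of length $T$ not contained in $c$ meets $c$ at no more than $N$ times. Let $B\geq1$ bound $\|P^t_v\|$ for all $v$ and $0\leq t\leq T$. Expanding the product we get
\[
\|R_w-P^T_v\|\leq B^{N+1}\bigl((1+\varepsilon)^N-1\bigr).
\]
Since the $f_v^{\pm1}$ are bounded, we can fix $\varepsilon$, independently of the splice, so that the entries of $M'_w-M_v$ have absolute value at most $(\eta-1)/2$. Then all entries of $M'_w$ are at least $(\eta+1)/2>1$.
\end{proof}

\begin{remark}
The expanding property is an invariant cone condition, of the kind that characterizes dominated splittings (Bochi--Gourmelon \cite{BG}). Proposition \ref{stable} is an elementary version of the stability of Anosov representations (Labourie \cite{La}). Its uniformity in the cover is in the spirit of the local to global principle of Kapovich--Leeb--Porti \cite{KLP}.
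\end{remark}

\section{Congruence quotients and surface groups}

We keep the notation $A(c)$, $\rho_u$ and $h_i$ of the previous section.

\begin{theorem}\label{main}
For every $n\geq3$ the group $\SL_n(\Z)$ contains a profinitely dense surface group.
\end{theorem}

The proof uses three splices. The first one turns $\Gamma_0$ into a surface group in which the complement of a handle already has Zariski dense holonomy. This complement is kept intact from then on, and takes care of all primes outside a finite set $\mathcal{P}$. The second one is just a cyclic cover. It provides a cut whose holonomy is diagonalizable over $\Z_p$ for $p\in\mathcal{P}$. The third one is made along this cut and repairs the primes in $\mathcal{P}$.

Note that if $c$ is a cut and $\tau$ a crossing arc in a surface $S$ of genus $g$, then $S\setminus(c\cup\tau)$ is connected. Its fundamental group is free of rank $2g-2\geq2$ and injects into $\pi_1(S)$.

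\begin{lemma}\label{zariski}
There are a surface $S$, an expanding representation $\rho:\pi_1(S)\to\SL_n(\Z)$, a cut $c$ and a crossing arc $\tau$ such that the holonomy group of $Y=S\setminus(c\cup\tau)$ is Zariski dense in $\SL_n$.
\end{lemma}

\begin{proof}
Take any cut of $S_0$, let $\gamma\in\Gamma_0$ be its class, and let $U$ be given by Lemma \ref{fuchsian} and Proposition \ref{stable}. Let $\mathfrak{l}$ be the Lie algebra of $L(\R)$ and let $V\subset\mathfrak{sl}_n(\R)$ be the real span of the subalgebras $u\mathfrak{l}u^{-1}$, $u\in U\cap Z(\gamma)$. We claim that $V$ generates the Lie algebra $\mathfrak{sl}_n(\R)$.

Let $\mathfrak{z}$ be the algebra of real matrices commuting with $\gamma$. It is a rational subspace, so $U\cap Z(\gamma)$ is dense in $U\cap\mathfrak{z}$. Hence $V$ contains $u\mathfrak{l}u^{-1}$ for all $u\in U\cap\mathfrak{z}$. Differentiating repeatedly at $u=1$ we see that $V$ contains the smallest subspace $V_0\supset\mathfrak{l}$ with $[\mathfrak{z},V_0]\subset V_0$.

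Choose a real basis $e_1,\ldots,e_n$ in which
\[
\gamma=\mathrm{diag}(\lambda,1,\ldots,1,\lambda^{-1}),\qquad\lambda>1,
\]
such that $e_1,e_2,e_n$ span the block $\R^3$ and the other vectors are fixed by $L$. The action of $\mathfrak{l}\simeq\mathfrak{sl}_2(\R)$ on this block is irreducible. So $\mathfrak{l}$ contains elements $\alpha E_{12}+\beta E_{2n}$ and $\alpha'E_{21}+\beta'E_{n2}$ with all four coefficients nonzero. Brackets with $E_{11}\in\mathfrak{z}$ show that $E_{12}$, $E_{2n}$, $E_{21}$ and $E_{n2}$ lie in $V_0$. Brackets with $E_{2j},E_{j2}\in\mathfrak{z}$ then give $E_{1j},E_{j1}\in V_0$ for $2<j<n$. The Lie algebra generated by $V_0$ contains also $E_{1n}=[E_{12},E_{2n}]$ and $E_{n1}=[E_{n2},E_{21}]$. So it contains $E_{1j}$ and $E_{j1}$ for all $j>1$, which proves the claim.

Now pick $u_0,\ldots,u_r\in U\cap Z(\gamma)$ with $V=\sum u_i\mathfrak{l}u_i^{-1}$. Let $(S,\rho)$ be the splice of the inclusion of $\Gamma_0$ by this sequence. It is expanding and integral. Let $c$ be the seam through the base point and let $\tau=\tau_0\cdots\tau_r$. Then $c$ is a cut and $\tau$ is a crossing arc for it.

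The set $Y=S\setminus(c\cup\tau)$ contains, for each $i$, the interior of the piece of index $i$ with $\tau_i$ removed. The fundamental group of the latter is a nonabelian free subgroup $F_i$ of $\Gamma_0$. These sets are joined inside $Y$ by an arc running parallel to $\tau$. Using this arc to fix base points, we see that the holonomy group of $Y$ contains all the groups $h_iu_iF_iu_i^{-1}h_i^{-1}$.

Let $H$ be its Zariski closure and put $L_i=u_iLu_i^{-1}$. Proper algebraic subgroups of $L$ are virtually solvable, so $F_i$ is Zariski dense in $L$ and $H\supset h_iL_ih_i^{-1}$. If $h_i\in H$ then $L_i\subset H$, and then $h_{i+1}\in h_iL_i\subset H$. Since $h_0=1$, induction shows that $H$ contains every $L_i$. Thus the Lie algebra of $H$ contains $V$, and $H=\SL_n$.
\end{proof}

From here on $S$, $\rho$, $c$, $\tau$ and $Y$ are those of Lemma \ref{zariski}, and $\pi=\pi_1(S,x)$. By Theorem \ref{sa} there are a finite nonempty set $\mathcal{P}$ of primes and an integer $k\geq1$ such that the closure of the holonomy group of $Y$ contains
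\[
W=\prod_{p\in\mathcal{P}}K_p(k)\times\prod_{p\notin\mathcal{P}}\SL_n(\Z_p).
\]
This is an open normal subgroup of $\SL_n(\Zh)$. In particular the choice of a conjugate of the holonomy group is irrelevant.

In order to prescribe the holonomy of a simple curve modulo an integer we need a supply of crossing arcs.

\begin{lemma}\label{arcs}
The classes of the crossing arcs for $c$ generate $\pi$.
\end{lemma}

\begin{proof}
Write $X$ as a disc $D$ with bands attached. Each boundary circle of $X$ contains an arc of $\partial D$, so we can arrange that $x^-$ and $x^+$ lie on $\partial D$, away from the bands. Let $\sigma$ be a chord of $D$ from $x^-$ to $x^+$.

Consider a band, whose core has ends $y,y'\in\partial D$. Among the three ways of pairing four points of a circle by chords, exactly one has a crossing. Hence, after exchanging $y$ and $y'$ if necessary, the chords $x^-y$ and $y'x^+$ are disjoint. Together with the core they form a crossing arc $\sigma'$. The loop $\sigma'\sigma^{-1}$ runs once through the given band and through no other. These loops, one for each band, generate $\pi_1(X,x^-)$. Finally $A(c)$ and $\sigma$ generate $\pi$, by van Kampen's theorem.
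\end{proof}

Say that $\delta\in\SL_n(\Z_p)$ is \textbf{split} if $\kappa^{-1}\delta\kappa$ is diagonal with distinct diagonal entries for some $\kappa\in\GL_n(\Z_p)$. This condition is open. In fact, simple roots of the characteristic polynomial stay in $\Q_p$ and move continuously under a small perturbation, the spectral projections move continuously as well, and $\GL_n(\Z_p)$ is open. Moreover $K_p(k)$ contains split elements, for instance the diagonal matrix with entries $(1+p^k)^{m_i}$, where the $m_i$ are distinct integers with sum zero.

\begin{lemma}\label{curve}
There are a finite cover $S_1$ of $S$ and a cut $d$ of $S_1$ such that $\delta=\rho(d)$ is split at every $p\in\mathcal{P}$ and $\overline{\rho(A(d))}\supset W$.
\end{lemma}

\begin{proof}
Since $\overline{\rho(\pi)}\supset W$, there is $g\in\pi$ such that $\rho(g)$ is split at every $p\in\mathcal{P}$. By openness there is $m\geq1$ such that the same holds for every element of $\SL_n(\Z)$ congruent to $\rho(g)$ modulo $m$.

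A generating set of a finite group generates it as a semigroup. So by Lemma \ref{arcs} there are crossing arcs $\tau_1,\ldots,\tau_r$ with
\[
\rho(\tau\tau_1\cdots\tau_r)\equiv\rho(g)\pmod m .
\]
Splice along $c$ with $u_0=\cdots=u_r=1$. The resulting surface $S_1$ is a cyclic cover of $S$ made of $r+1$ copies of $X$, and the representation is the restriction of $\rho$. Draw $\tau$ in the copy of index $0$ and $\tau_i$ in the copy of index $i$. The union $d$ of these arcs is a simple closed curve through the base point. It crosses each seam once, so it is a cut. Its class is $\tau\tau_1\cdots\tau_r$, so $\rho(d)$ is split at every $p\in\mathcal{P}$.

The copy of $Y$ in the piece of index $0$ is disjoint from $d$. As $S_1\setminus d$ is connected, $\rho(A(d))$ contains a conjugate of the holonomy group of $Y$, and therefore its closure contains $W$.
\end{proof}

The last ingredient is the gluing matrix.

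\begin{lemma}\label{local}
Let $\delta\in\SL_n(\Z)$ be split at every $p\in\mathcal{P}$, and let $U$ be a neighborhood of $1$ in $\GL_n(\R)$. There is $u\in Z(\delta)$ with $u,u^{-1}\in U$ such that $\SL_n(\Zh)$ is generated by
\[
W,\qquad uWu^{-1}\cap\SL_n(\Zh)\qquad\mbox{and}\qquad u^{-1}Wu\cap\SL_n(\Zh).
\]
\end{lemma}

\begin{proof}
For $p\in\mathcal{P}$ let $\kappa_p\in\GL_n(\Z_p)$ diagonalize $\delta$. The eigenvalues being distinct, $\kappa_p^{-1}\Q_p[\delta]\kappa_p$ is the algebra of all diagonal matrices. By weak approximation the rational vector space $\Q[\delta]$ is dense in $\R[\delta]\times\prod_{p\in\mathcal{P}}\Q_p[\delta]$. So there is an invertible $u\in\Q[\delta]$ with $u^{\pm1}\in U$ such that for each $p\in\mathcal{P}$
\[
\kappa_p^{-1}u\kappa_p=\mathrm{diag}(z_1,\ldots,z_n),
\]
where $z_i\in\Q_p$ has valuation $ki$.

Fix $p\in\mathcal{P}$, $i\neq j$ and $s\in\Z_p$. Let $e\in\SL_n(\Zh)$ have component $\kappa_p(1+sE_{ij})\kappa_p^{-1}$ at $p$ and component $1$ at the other primes. The components of $u^{-1}eu$ and $ueu^{-1}$ at $p$ are
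\[
\kappa_p\bigl(1+s\,z_jz_i^{-1}E_{ij}\bigr)\kappa_p^{-1}
\qquad\mbox{and}\qquad
\kappa_p\bigl(1+s\,z_iz_j^{-1}E_{ij}\bigr)\kappa_p^{-1},
\]
and their other components are $1$. If $i<j$ the first of these lies in $K_p(k)$, so that $e\in uWu^{-1}$. If $i>j$ the second one does, so that $e\in u^{-1}Wu$.

Elementary matrices generate $\SL_n(\Z_p)$, and $\kappa_p$ normalizes this group. Hence the three subgroups generate a group containing the factor $\SL_n(\Z_p)$ for every $p\in\mathcal{P}$. The product of the remaining factors lies in $W$.
\end{proof}

\noindent\textbf{End of proof of Theorem \ref{main}:}
Take $S_1$, $d$ and $\delta$ as in Lemma \ref{curve}. The restriction of $\rho$ to $\pi_1(S_1)$ is expanding. Let $U$ be the neighborhood that Proposition \ref{stable} gives for this restriction and the cut $d$, and then let $u$ be given by Lemma \ref{local}. Put $\ell=[\SL_n(\Zh):W]$. Since $W$ is normal, it contains the $\ell$-th power of every element of $\SL_n(\Zh)$.

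Splice along $d$ by the sequence
\[
(u_0,\ldots,u_{2\ell})=(\underbrace{1,\ldots,1}_{\ell},\underbrace{u,\ldots,u}_{\ell},u^{-1}),
\]
and let $\Gamma\subset\SL_n(\Z)$ be the image of the resulting representation. By Proposition \ref{stable} and Lemma \ref{faithful}, $\Gamma$ is a surface group.

Write $\Delta=\rho(A(d))$. By (\ref{contains}) with $i=0$ we have $\overline{\Gamma}\supset\overline{\Delta}\supset W$. Use the same crossing arc in the first $\ell$ pieces, and likewise in the next $\ell$ pieces. Then $h_\ell$ is an $\ell$-th power in $\SL_n(\Z)$ and $h_{2\ell}$ is a product of two such powers. So both belong to $W\subset\overline{\Gamma}$. Now (\ref{contains}) for $i=\ell$ and $i=2\ell$, together with (\ref{piece}), shows that $\overline{\Gamma}$ contains
\[
u\Delta u^{-1}\cap\SL_n(\Z)\qquad\mbox{and}\qquad u^{-1}\Delta u\cap\SL_n(\Z).
\]
The first of these groups equals $u\Delta u^{-1}\cap\SL_n(\Zh)$. As $\SL_n(\Zh)$ is open in $\SL_n(\mathbb{A}_f)$, it is dense in $u\overline{\Delta}u^{-1}\cap\SL_n(\Zh)$. Hence $\overline{\Gamma}$ contains $uWu^{-1}\cap\SL_n(\Zh)$, and in the same way it contains $u^{-1}Wu\cap\SL_n(\Zh)$. Lemma \ref{local} gives $\overline{\Gamma}=\SL_n(\Zh)$, and $\Gamma$ is profinitely dense by Theorem \ref{csp}.
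\hfill$\Box$

\section{Maximal subgroup theorem}

We can now answer the question of Prasad and Tits. The passage from a profinitely dense subgroup to a maximal one is the argument of Margulis and Soifer \cite{MS}, which is short enough to be included.

\begin{theorem}\label{maximal}
Let $n\geq3$ and let $\Lambda$ be a subgroup of finite index of $\SL_n(\Z)$. Then $\Lambda$ contains a profinitely dense surface group, and $\Lambda$ has a maximal subgroup of infinite index that contains a surface group. In particular $\SL_3(\Z)$ has a maximal subgroup of infinite index that is not virtually free.
\end{theorem}

\begin{proof}
Let $\Gamma$ be given by Theorem \ref{main}. The group $\Gamma\cap\Lambda$ has finite index in $\Gamma$, so it is a surface group. Let $\Lambda'$ be a subgroup of finite index of $\Lambda$ containing it, and choose a normal subgroup $N$ of finite index of $\SL_n(\Z)$ inside $\Lambda'$. From $\Gamma N=\SL_n(\Z)$ we get $\Lambda=(\Gamma\cap\Lambda)N\subset\Lambda'$. Thus $\Gamma\cap\Lambda$ is profinitely dense in $\Lambda$.

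It is a proper subgroup, because $\Lambda$ contains $\Z^2$ and a surface group does not. Since $\Lambda$ is finitely generated, the union of a chain of proper subgroups is proper. By Zorn's lemma $\Gamma\cap\Lambda$ lies in a maximal subgroup $M$ of $\Lambda$, and by profinite density $M$ has infinite index.

Any subgroup of finite index of $M$ meets $\Gamma\cap\Lambda$ in a surface group. Surface groups are not free, whereas subgroups of free groups are. Therefore $M$ is not virtually free.
\end{proof}

\begin{remark}
For $n\geq4$ the maximal subgroups of Margulis and Soifer fail to be virtually free because they contain $\Z^2$. Theorem \ref{maximal} avoids abelian subgroups altogether. It leaves open whether a maximal subgroup of infinite index of $\SL_3(\Z)$ can contain $\Z^2$, as well as Kapovich's question whether $\Z^2*\Z$ embeds in $\SL_3(\Z)$ (see \cite{DH}).
\end{remark}

\end{document}
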